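# The Eyring–Kramers law for the Glauber-Exclusion process in dimensions two and three: a corrector approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Glauber-Exclusion process superposes spin flips and a diffusively accelerated symmetric exclusion on a torus of side $L$. In general it is not reversible, and its invariant measure is not known. We study the low-temperature regime with two stable densities. When the stirring strength exceeds a constant independent of $L$, we determine the spectral gap, the mixing times and the stationary law of the number of particles up to a factor $1+o(1)$. The transition rates have an anomalous form: $A\,L^{\alpha}e^{-HL^2}$ in dimension two and $A\,e^{-HL^3+\alpha L}$ in dimension three. We identify all the constants. The flip rates need not be attractive or symmetric. The proof constructs an approximate invariant measure from correctors of the exclusion process, and compares it with the true one by an energy estimate that gives comparable weight to rare and typical densities.

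## 1. Introduction

De Masi, Ferrari and Lebowitz [12] introduced the Glauber-Exclusion process as a microscopic model for reaction-diffusion equations. Tran [27] proved cutoff at high temperature for attractive rates in dimensions one and two. This paper is about low temperature, where the process is metastable. We describe the model in occupation variables.

**Notations.** Let $d\in\{2,3\}$, $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $N=L^d$ and $\mathcal X=\{0,1\}^\Lambda$. The *slice* $\mathcal X_K$ is the set of configurations with $|\eta|=K$ particles, and $\nu_K$ is the uniform measure on it. We write $\mathbb E_\rho$ for expectation under the product measure of density $\rho$, and $s_x=1-2\eta_x$.

Flipping site $x$ turns $\eta$ into $\eta^x$, and exchanging sites $x,y$ turns it into $\eta^{xy}$. The corresponding increments of a function $f$ are $\nabla_xf$ and $\nabla_{xy}f$. Translations are denoted by $\tau_x$, and $\Sigma f=\sum_x\tau_xf$. The exclusion generator is $\mathcal L_E=\sum_e\nabla_e$, where $e$ runs over nearest-neighbor edges, and $\mathcal S=L^2\mathcal L_E$.

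**Flip-rate function.** Fix $m\ge1$ and a strictly positive function $c$ of $(\eta_x)_{|x|\le m}$. The process has generator
$$\mathcal L=\kappa\,\mathcal S+\sum_{x}(\tau_xc)\,\nabla_x ,$$
where the *stirring strength* $\kappa>0$ does not depend on $L$. After a linear change of time, this is the process of [27] with flip rate $c/\kappa$. We write $P_t$ for its semigroup and $\pi$ for its invariant measure.

**Reaction function.** Let $c^+=(1-\eta_0)c$ and $c^-=\eta_0c$, and put
$$B(\rho)=\mathbb E_\rho c^+,\qquad D(\rho)=\mathbb E_\rho c^-,\qquad R=B-D .$$
The hydrodynamic limit is $\partial_t\rho=\kappa\Delta\rho+R(\rho)$. In the terminology of [27], the temperature is low when $R$ has several roots. We consider the non-degenerate bistable case.

**Hypothesis 1 (Low temperature).** $R$ has exactly three roots $\rho_-<\rho_0<\rho_+$ in $[0,1]$, and they are simple.

**Example 1 (Rates of De Masi et al.).** Let $c=(1-\gamma s_0s_{e_1})(1-\gamma s_0s_{-e_1})$ and $y=2\rho-1$. Then $B=\frac12(1-y)(1+\gamma y)^2$, $D=\frac12(1+y)(1-\gamma y)^2$ and $R=(2\gamma-1)y-\gamma^2y^3$. Hypothesis 1 holds for $1/2<\gamma<1$.

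**The mixing times and the spectral gap.** Let $\mathrm d(t)=\max_\eta\|P_t(\eta,\cdot)-\pi\|_{TV}$ and $\mathrm t_{\rm mix}(\epsilon)=\inf\{t:\mathrm d(t)\le\epsilon\}$. We write $\mathtt{gap}$ for the least real part of a non-zero eigenvalue of $-\mathcal L$. At low temperature these quantities should be governed by rare transitions between the densities $\rho_-$ and $\rho_+$. An *Arrhenius law* gives the exponential order of the transition rates. An *Eyring–Kramers law* gives the rates up to a factor $1+o(1)$.

**Literature.** Dynamical large deviations for the model are proved in [17, 20], and stationary large deviations in dimension one in [14]. Rapid mixing and cutoff at high temperature are the subject of [26, 27]. At low temperature, Tsunoda [28] proved an exponential lower bound on the mixing time in dimension one. He conjectured an Arrhenius law and, referring to [18, Chapter 10], described the metastable behavior of the model as a longstanding open problem. The problem is also posed in [14]. Stationary and critical fluctuations are studied in [9, 11, 15], under smallness assumptions on the flip rates similar to ours.

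Eyring–Kramers laws are known for reversible diffusions [8, 16] and for non-reversible dynamics with a Gibbs invariant measure [19, 21]. Without a Gibbs measure, Bouchet and Reygner [6, 7] derived the prefactor formally and expressed it through Riccati equations. A rigorous result for exit problems in finite dimension is [22]. For spatially extended systems, the closest results concern the reversible stochastic Allen–Cahn equation [2, 3] and the hyperbolic $\phi^4$ model [1]. They rely on an explicit invariant measure.

**Our contribution.** We prove the Eyring–Kramers law for the Glauber-Exclusion process in dimensions two and three, for every bistable flip rate and every sufficiently large fixed $\kappa$. The prefactor is not asymptotically constant in general. It is a power of $L$ in dimension two and an exponential of $L$ in dimension three. The power is related to the divergence that is removed by a counterterm in [3]. A particle system has no counterterm, so the divergence appears in its mixing time. We also obtain sharp large deviations for the number of particles under the unknown invariant measure.

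## 2. Results

We first define the constants. Put
$$g=\begin{cases}\log L&(d=2),\\ L&(d=3),\end{cases}\qquad \chi=\rho(1-\rho),\qquad V(\rho)=\int_{\rho_0}^\rho\log\frac DB,\qquad z=\frac{\rho B}{(1-\rho)D}.$$
The function $z$ is smooth and positive on $[0,1]$. We use four functions of $\eta$ in which $\rho$ is a parameter:
$$c^\dagger(\eta)=z^{s_0}c(\eta^0),\qquad U=c^\dagger-c,\qquad Y=s_0c^\dagger,\qquad X=\frac{c^+}{B}-\frac{c^-}{D}.$$
For any such function $a$, let $\tilde a,\tilde a',\tilde a''$ be the value and the first two derivatives of $\rho'\mapsto\mathbb E_{\rho'}a$ at $\rho'=\rho$, with the parameter frozen. Let $a^\circ$ be $a$ minus its $\mathbb E_\rho$-orthogonal projection on the affine functions of $\eta$.

The microscopic ingredient is the symmetric bilinear form
$$\mathcal C_L(a,b)=\mathbb E_\rho\big[\Sigma a^\circ\,(1-\mathcal S)^{-1}\Sigma b^\circ\big].$$
By Lemma 22, $\mathcal C_L=g\,\mathcal C^{(1)}+\mathcal C^{(0)}+o(1)$, where
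$$\mathcal C^{(1)}(a,b)=\frac{\chi^2\tilde a''\tilde b''}{8\pi}\quad(d=2),\qquad \mathcal C^{(1)}(a,b)=\int_0^\infty\sum_{x\in\mathbb Z^3}\mathbb E_\rho\big[\tau_xa^\circ\,e^{t\mathcal L_E}b^\circ\big]dt\quad(d=3).\tag{1}$$

The macroscopic ingredient is a family of Riccati equations. For $k\in\mathbb Z^d$ let $\lambda_k=4\pi^2|k|^2$. For $k\ne0$ and large $\kappa$, Lemma 14 gives a unique $C^1$ function $q_k:[0,1]\to[-1,1]$ such that
$$R\,\partial_\rho q_k-2\kappa\lambda_kq_k(1-\chi q_k)+\tilde U''+2\tilde Y'q_k+(B+D)q_k^2=0.\tag{2}$$
Put $S_k=\chi/(1-\chi q_k)$ for $k\neq0$, and $S_0=0$. Define
$$E_1=\frac{\mathcal C^{(1)}(X,U)}\kappa,\qquad E_0=\frac{\mathcal C^{(0)}(X,U)}\kappa+\frac{\tilde X''}2\sum_{k\in\mathbb Z^d}\Big(S_k-\chi-\frac{\chi^2\tilde U''}{\kappa(1+2\lambda_k)}\Big).$$
The summands are $O(|k|^{-4})$, so the series converges. Finally let
$$H_\pm=V(\rho_0)-V(\rho_\pm),\qquad \alpha_\pm=\int_{\rho_\pm}^{\rho_0}E_1,\qquad A_\pm=\frac1{2\pi}\sqrt{|R'(\rho_\pm)|\,R'(\rho_0)\frac{B(\rho_\pm)}{B(\rho_0)}}\;\exp\int_{\rho_\pm}^{\rho_0}E_0 .$$
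These numbers do not depend on $L$.

Fix a compact interval $I\subset(0,1)$ containing the three roots in its interior. There is $\kappa_0=\kappa_0(c,d,I)$ such that the following three theorems hold under Hypothesis 1, for every fixed $\kappa\ge\kappa_0$, as $L\to\infty$.

**Theorem 1 (Eyring–Kramers law).** *We have $\mathtt{gap}=(1+o(1))(\mathsf k_-+\mathsf k_+)$, where*
$$\mathsf k_\pm=A_\pm L^{\alpha_\pm}e^{-H_\pm L^2}\quad(d=2),\qquad\qquad \mathsf k_\pm=A_\pm e^{-H_\pm L^3+\alpha_\pm L}\quad(d=3).$$

The second result converts this into sharp mixing times.

**Theorem 2 (Mixing times).** *Let $p_*=\max(\mathsf k_-,\mathsf k_+)/(\mathsf k_-+\mathsf k_+)$. Then $\mathrm d(t)=p_*e^{-(\mathsf k_-+\mathsf k_+)t}+o(1)$ uniformly in $t\ge N^2$. In particular, for $0<\epsilon<1/2$,*
$$\mathrm t_{\rm mix}(\epsilon)=(1+o(1))\,\frac{\log(p_*/\epsilon)}{\mathsf k_-+\mathsf k_+}.$$

The third result describes the invariant measure. Let $\mathcal X^-=\{|\eta|\le N\rho_0\}$ and $\mathcal X^+=\mathcal X\setminus\mathcal X^-$.

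**Theorem 3 (Sharp stationary large deviations).** *There are constants $Z_L$ such that, uniformly in $\rho=K/N\in I$,*
$$\pi(\mathcal X_K)=\frac{1+o(1)}{Z_L\sqrt{B(\rho)D(\rho)}}\exp\Big(-NV(\rho)+\int_{\rho_0}^\rho(gE_1+E_0)\Big).\tag{3}$$
*Moreover $\pi(\mathcal X^+)/\pi(\mathcal X^-)=(1+o(1))\,\mathsf k_-/\mathsf k_+$.*

Thus, when $H_-=H_+$ and $\alpha_-\ne\alpha_+$, the anomalous term decides which phase carries the invariant measure.

**Example 2.** Take the rates of Example 1 in dimension two. Near $\gamma=1/2$ and $y=0$ we have $\tilde X''\sim-12y$ and $\tilde U''\to16$. Hence $\kappa\alpha_\pm\sim3(2\gamma-1)/(2\pi)$ as $\gamma\downarrow1/2$, and the exponent is not zero.

*Remark.* Some lower bound on $\kappa$ is natural. If $4\pi^2\kappa<R'(\rho_0)$, the constant profile $\rho_0$ has several unstable directions and should no longer be the relevant saddle. A similar condition is imposed in [1, 3]. We do not find the optimal $\kappa_0$. We also do not treat $d\ge4$, where further divergent terms appear.

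**Structure of the proof.** Section 3 contains estimates for polynomials on a slice. In Section 4 we introduce correctors and compute how the generator acts on their exponentials. In Section 5 we use one corrector to build an approximate invariant measure, and a second one to build a weight that cancels the exponential smallness of the rare slices. In Section 6 we reduce the problem to a birth-and-death chain and prove the theorems. The appendix treats the two-particle Green function. The idea of improving a reference measure by a two-point interaction comes from [4, 11]. Here interactions of higher degree are needed as well.

## 3. Polynomials on a slice

Until the end of Section 5, constants depend only on $c,d,I$, and not on $\kappa$, $K$ or $L$. We take $\kappa$ large, and then $L$ large. We set
$$\delta=N^{-1/9},$$
and often use $L^{-2}\le g/N$, $g\le L$ and $g/\sqrt N\le N^{-1/6}$.

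Fix $K$, and put $\rho=K/N$, $\omega_x=\eta_x-\rho$ and $\omega_A=\prod_{x\in A}\omega_x$. A *polynomial* is a function $f=\sum_Af(A)\omega_A$ whose degree is bounded independently of $L$. We write $|f|_p$ for the $\ell^p$ norm of its coefficients, $\partial_x$ for the derivative in $\omega_x$, and $\partial_J=\prod_{x\in J}\partial_x$. A *local function* is a function of $(\eta_x)_{|x|\le m}$ with bounded coefficients. Note that $a^\circ$ is the part of $a$ of degree at least two.

Since $\omega_x^2=\chi+(1-2\rho)\omega_x$, the product $\omega_A\omega_{A'}$ is a combination of the $\omega_E$ with $A\triangle A'\subset E\subset A\cup A'$, with coefficients in $[-1,1]$. Hence
$$|fh|_1\lesssim|f|_1|h|_1,\qquad |fh|_2\lesssim|f|_2|h|_2.\tag{4}$$
For the second bound, apply Cauchy–Schwarz to the sum over the set $(A\cup A')\setminus E$. Both bounds hold for any subfamily of the terms of the expanded product.

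The linear part of a translation-invariant polynomial vanishes on $\mathcal X_K$, and we discard it. A translation-invariant polynomial is *tame* if $|f|_1\lesssim N$ and $|f|_2\lesssim1$.

**Lemma 4 (Moments).** *For each fixed $p<\infty$, every polynomial satisfies $\|f\|_{L^p(\nu_K)}\lesssim|f|_2$.*

*Proof.* The cases $K\in\{0,N\}$ are trivial. Let $T$ be a uniform subset of $\Lambda$ of size $\lfloor N/2\rfloor$, and let $f_T=\sum_{A\subset T}f(A)\omega_A/\mathbb P(A\subset T)$. Then $f$ is the average of $f_T$, and $|f_T|_2\lesssim|f|_2$.

By Stirling's formula, the marginal of $\nu_K$ on $T$ has density at most
$$\max_j\mathbb P(\mathrm{Bin}(N-|T|,\rho)=j)\big/\mathbb P(\mathrm{Bin}(N,\rho)=K)\lesssim1$$
with respect to the product measure. Under the product measure, the $\omega_x$ are conditional expectations of independent symmetric signs. Jensen's inequality and Bonami's moment inequality for polynomials in such signs [5] finish the proof. ∎

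Put
$$\Gamma(f,h)=\frac{L^2}2\sum_e\nabla_ef\,\nabla_eh,\qquad\Gamma(f)=\Gamma(f,f),\qquad\Gamma_0(f)=\frac1{2N}\sum_{\{x,y\}}(\nabla_{xy}f)^2 .$$

**Lemma 5 (Form bound).** *If $f$ is tame, then for every function $u$,*
$$|\nu_K(fu^2)|+\nu_K(\Gamma_0(f)u^2)\lesssim\nu_K(\Gamma_0(u)+u^2).$$

*Proof.* We may take $f$ homogeneous of degree $n\ge2$. Let $\mathcal B=N^{-1}\sum_{\{x,y\}}\nabla_{xy}$. Since $\sum_x\omega_x=0$ on the slice, $\mathcal B\omega_A=-|A|\omega_A+O(1/N)$. Consider the Euclidean vectors $f_j=(\partial_Jf)_{|J|=j}$. As $\sum_J|\partial_Jf|_1\lesssim N$,
$$\mathcal Bf_j=-(n-j)f_j+O(1).\tag{5}$$
We also have the pointwise bounds
$$\frac1N\sum_{\{x,y\}}\|\nabla_{xy}f_j\|^2\lesssim\|f_{j+1}\|^2+\|f_{j+2}\|^2,\qquad\frac1N\sum_{\{x,y\}}\langle\nabla_{xy}f_j,f_j\rangle^2\lesssim\|f_j\|^2,$$
the first for $j\ge0$ and the second for $j\ge1$. The first follows from $|\nabla_{xy}h|\le|\partial_xh|+|\partial_yh|+|\partial_x\partial_yh|$. For the second, $|\nabla_{xy}\partial_Jf|\le|\partial_x\partial_Jf|_1+|\partial_y\partial_Jf|_1$. The matrix $(|\partial_x\partial_Jf|_1)_{x,J}$ has bounded row and column sums by translation invariance, so its operator norm is bounded.

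By reversibility,
$$\nu_K\big(\langle-\mathcal Bf_j,f_j\rangle u^2\big)=\frac1{2N}\sum_{\{x,y\}}\nu_K\Big(2\langle\nabla_{xy}f_j,f_j\rangle\,u\nabla_{xy}u+\|\nabla_{xy}f_j\|^2u(\eta)u(\eta^{xy})\Big).$$
So for $1\le j<n$ the numbers $T_j=\nu_K(\|f_j\|^2u^2)$ satisfy
$$T_j\lesssim T_j^{1/2}\,\nu_K(\Gamma_0(u)+u^2)^{1/2}+T_{j+1}+T_{j+2}.$$
Since $T_n=|f|_2^2\,\nu_K(u^2)$, downward induction bounds $T_1,\dots,T_n$, and hence $\nu_K(\Gamma_0(f)u^2)$. Finally, (5) with $j=0$ and summation by parts give
$$|\nu_K(fu^2)|\lesssim\nu_K(\Gamma_0(f)u^2)^{1/2}\nu_K(\Gamma_0(u))^{1/2}+\nu_K(u^2).\qquad∎$$

Let $\Phi$ be tame, with $|\nabla_e\Phi|\lesssim1/L$ pointwise. The measure *tilted by $\Phi$* is the probability measure $\mu\propto e^{\Phi/\kappa}\nu_K$. We write $\|u\|_\mu^2=\mu(\Gamma(u)+u^2)$.

**Lemma 6 (Tilted measures).** *For $|t|\le20$ we have $\nu_K(e^{t\Phi/\kappa})=1+O(1/\kappa)$. For tame $f$ and all $u$,*
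$$|\mu(fu^2)|\lesssim\|u\|_\mu^2,\qquad\mathrm{Var}_\mu(u)\lesssim\mu(\Gamma(u)).$$

*Proof.* Let $h^2=d\mu/d\nu_K$. Since $\nabla_{xy}\Phi$ is bounded, $\Gamma_0(uh)\lesssim h^2(\Gamma_0(u)+\kappa^{-2}\Gamma_0(\Phi)u^2)$. Apply Lemma 5 to $\Phi$ and $uh$, and absorb the resulting term. This gives
$$\nu_K(\Gamma_0(uh))\lesssim\mu(\Gamma_0(u))+\kappa^{-2}\mu(u^2).\tag{6}$$
Lemma 5 now yields $|\mu(fu^2)|\lesssim\mu(\Gamma_0(u)+u^2)$. Taking $u=1$, $f=\Phi$ and the tilt $t\Phi$, we get $\partial_t\log\nu_K(e^{t\Phi/\kappa})=O(1/\kappa)$. This proves the first claim.

If $\mu(u)=0$, then $\nu_K(uh)^2=\nu_K(uh(1-h))^2\lesssim\mu(u^2)/\kappa$. The generator $\mathcal B$ has spectral gap $1$ [13]. With (6), this gives $\mu(u^2)\lesssim\mu(\Gamma_0(u))$.

It remains to check that $\mu(\Gamma_0(u))\lesssim\mu(\Gamma(u))$. Write each exchange as a product of $O(L)$ nearest-neighbor exchanges, along a path that changes one coordinate at a time. Each edge is used by $O(NL)$ pairs, and $\Phi$ changes by $O(1)$ on the way. Cauchy–Schwarz gives the bound. ∎

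By Hölder's inequality, an $L^4(\nu_K)$ bound on a function implies the same $L^2$ bound under a tilted measure. This remains true after multiplying the function by the density of one tilted measure with respect to another. We use these facts without comment.

## 4. Correctors

### 4.1 Definitions and size

Frequencies $k$ range over $\mathbb Z^d\cap(-L/2,L/2]^d$. The discrete Laplace eigenvalues satisfy
$$\lambda_k^L=2L^2\sum_i\big(1-\cos(2\pi k_i/L)\big)=\lambda_k+O(|k|^4/L^2),\qquad\lambda_k^L\asymp\lambda_k.$$
For a real even sequence $h=(h_k)$, let
$$\check h(x)=\frac1N\sum_kh_ke^{2\pi ik\cdot x/L},\qquad Q[h]=\frac12\sum_{x\ne y}\check h(x-y)\,\omega_x\omega_y .$$
By Parseval's identity, $|Q[h]|_2\le\|h\|_2$ and $|Q[h]|_1\le N\|h\|_2$. On the slice, $Q[\mathbf 1_{\{0\}}]=-\chi/2$.

**Definition 7 (Corrector).** A *corrector* is a polynomial
$$F=(1-\mathcal S)^{-1}\Sigma a^\circ+Q[r],$$
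with $a$ local and $|r_k|\lesssim(1+|k|)^{-4}$. Its *symbol* is $\hat F_k=\tilde a''/(1+2\lambda_k)+r_k$.

A set is *crowded* if it contains two distinct sites at distance at most $2m$.

**Definition 8 (Error terms).** A function on $\mathcal X_K$ is *small* if it lies between two tame polynomials and its $L^4(\nu_K)$ norm is $O(\delta)$. It is *negligible* if it is the sum of a small function and a tame polynomial whose coefficients are supported on crowded sets.

By Lemma 4, an invariant polynomial with $|f|_1\lesssim N$ and $|f|_2\lesssim\delta$ is small. In particular $Q[h]$ is small if $\max_k|h_k|\lesssim g/N$.

Let $A_t$ be the exclusion process with generator $\mathcal S$, started from a set $A$ of size $n$. Then $e^{t\mathcal S}\omega_A=\mathbb E\,\omega_{A_t}$. The one-particle kernel is $O(\zeta_t)$, where $\zeta_t=\max\{N^{-1},(1+L^2t)^{-d/2}\}$. Liggett's inequality $\mathbb P(E\subset A_t)\le\prod_{y\in E}\mathbb P(y\in A_t)$ [23, Proposition VIII.1.7] gives
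$$\mathbb P(A_t=E)\lesssim\zeta_t^n,\qquad\sum_x\mathbb P(A_t=E+x)\lesssim\zeta_t^{n-1},\qquad\int_0^\infty e^{-t}\,\mathbb P(A_t\text{ is crowded})\,dt\lesssim\frac gN.\tag{7}$$
The last bound is a version of the anti-concentration estimate of [27]. By Schur's test it has the following consequence. If $f$ is supported on crowded sets and $\varphi=(1-\mathcal S)^{-1}f$, then
$$|\varphi|_2^2+\frac{L^2}2\sum_e|\nabla_e\varphi|_2^2=\sum_Af(A)\varphi(A)\lesssim\frac gN|f|_2^2.\tag{8}$$

Write a corrector as $F=F_2+F_3$, where $F_2$ has degree two and $F_3$ collects the higher degrees. For an edge $e=\{x,y\}$,
$$L\nabla_eF=(\eta_y-\eta_x)\phi_e,\qquad\phi_e=L\sum_{A\not\ni x,y}\big(F(A\cup x)-F(A\cup y)\big)\omega_A .$$
We also use the seminorm $[\phi]=\sum_v|\partial_v\phi|_2$.

**Lemma 9 (Size of a corrector).**

1. *$F_2=Q[h]$, where $h_k=\hat F_k+O(g/N)$ and $|h_k|\lesssim(1+|k|)^{-2}$.*
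2. *$F$ is tame, $|F_3|_2\lesssim\delta$, $|F|_\infty\lesssim g/N$, and $\sum_{A\text{ crowded}}|F(A)|\lesssim g$.*
3. *Let $\phi_e^1=L\sum_v(\check h(x-v)-\check h(y-v))\omega_v$ and $\phi_e^2=\phi_e-\phi_e^1$. Then*
$$|\phi_e^i|_1\lesssim1,\qquad|\phi_e^i|_2\lesssim\sqrt{g/N},\qquad[\phi_e^2]\lesssim\sqrt{g/N}\,\log^4L .$$

*Proof.* Part 1 is Lemma 21. Since $d\le3$, it implies that $F_2$ is tame. It also gives $|\check h|\lesssim g/N$ and $|\phi_e^1|_2\lesssim\sqrt{g/N}$. The linear part of $\phi_e$ differs from $\phi_e^1$ only by the two terms $v\in\{x,y\}$, whose coefficients are $O(\sqrt{g/N})$.

The contribution of $Q[r]$ to $|\phi_e|_1$ is $O((\sum_k\lambda_kr_k^2)^{1/2})=O(1)$ by Cauchy–Schwarz. So we may assume that
$$F=\int_0^\infty e^{-t}f_t\,dt,\qquad f_t=e^{t\mathcal S}\Sigma\omega_A,\qquad|A|=n\ge2 .$$
Then $|f_t|_1=N$ and $|f_t|_\infty\lesssim\zeta_t^{n-1}$. For $n\ge3$, this gives $|F|_2^2\lesssim N\int te^{-t}\zeta_t^2\,dt\lesssim N^{-1/3}$. The rest of part 2 follows from (7), and the bound on $|\phi_e|_2$ follows from (8).

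*The $\ell^1$ bound.* We use an entropy argument in the spirit of Nash [25]. Let $\phi_{e,t}$ be the function $\phi_e$ associated with $f_t$. Let $p_t$ be the law of $A_t$, and $\mathrm{Ent}(t)$ its Shannon entropy. Each set is moved by at most $2dn$ edges, and $(a-b)\log(a/b)\ge2(a-b)^2/(a+b)$. Translation invariance and Cauchy–Schwarz therefore give
$$|\phi_{e,t}|_1\le L\sum_{e'}\sum_E|p_t(E^{e'})-p_t(E)|\lesssim\mathrm{Ent}'(t)^{1/2}.$$
Moreover $\mathrm{Ent}(t)=n\log(1/\zeta_t)+O(1)$. The lower bound comes from (7). The upper bound comes from subadditivity, because each particle in the stirring construction is a simple random walk. Hence $\mathrm{Ent}(2T)-\mathrm{Ent}(T)\lesssim1$, and $\int_T^{2T}|\phi_{e,t}|_1dt\lesssim\sqrt T$. Summing over dyadic $T$ gives $|\phi_e|_1\lesssim1$.

*The seminorm.* Let $n\ge3$. By the spectral theorem,
$$N|\phi_{e,t}|_2^2\lesssim t^{-1}|f_{t/2}|_2^2\lesssim t^{-1}N\zeta_t^2 .$$
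By the tail bound for random walks, sites farther than $(1+L\sqrt t)\log^2L$ from $e$ contribute $O(L^{-10})$ to $[\phi_{e,t}]$. There are $O(\zeta_t^{-1}\log^6L)$ other sites. Hence $[\phi_{e,t}]\lesssim(\zeta_t/t)^{1/2}\log^3L+L^{-10}$. Integrating against $e^{-t}$ gives the claim. ∎

In particular, Lemma 6 applies to measures tilted by correctors.

### 4.2 Exchanges and flips

We will use the following *anchoring bound*. If $\psi_v$ does not depend on $\eta_v$, then
$$\Big|\Sigma\Big(\sum_v\omega_v\psi_v\Big)\Big|_2\lesssim\sqrt N\sum_v|\psi_v|_2.\tag{9}$$
Indeed, a given monomial appears in only boundedly many translates of $\omega_v\psi_v$.

**Lemma 10 (Exchanges).** *Let $F$ be as in Definition 7, and let $\Phi$ be a corrector. Up to invariant polynomials with $|\cdot|_1\lesssim N$ and $|\cdot|_2\lesssim\delta$,*
$$F=Q[\hat F],\qquad\mathcal SF=-\Sigma a^\circ+Q[\tilde a''-2\lambda\hat F],\qquad\Gamma(F,\Phi)=\mathbb E_\rho\Gamma(F,\Phi)+Q[2\chi\lambda\hat F\hat\Phi].$$
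*Moreover $\|\Gamma(F)\|_{L^p(\nu_K)}\lesssim g$, and $L^2\sum_e|\nabla_eF|^3$ is small.*

*Proof.* The first formula is contained in Lemma 9.

On an even pair kernel, $\mathcal S$ acts as $2L^2$ times the lattice Laplacian with the edges at the origin removed. Thus $\mathcal SQ[r]-Q[-2\lambda^Lr]$ is supported on neighboring pairs. Its coefficients are $2L^2(\check r(x)-\check r(0))=O(g/N)$, with $|x|=1$. Together with $\mathcal S(1-\mathcal S)^{-1}=(1-\mathcal S)^{-1}-1$, this gives the second formula.

For the third, write $\Gamma(F,\Phi)=\frac12\sum_e(\eta_x-\eta_y)^2\phi_e\phi_e'$, where $\phi'_e$ is associated with $\Phi$. Split $\phi_e$ and $\phi'_e$ as in Lemma 9, and expand into monomials $\omega_E$. The total $\ell^1$ mass is $O(N)$.

Consider the terms in which $E$ contains a site coming from $(\eta_x-\eta_y)^2$, from $\phi_e^2$ or from $\phi_e'^2$. Use such a site as the anchor in (9). By (4), these terms have total $\ell^2$ norm $O(\sqrt N\,(g/N)\log^4L)=O(\delta)$.

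In any other term with $|E|\ge2$, one site of $E$ comes from $\phi_e^1$ and one from $\phi_e'^1$, and $(\eta_x-\eta_y)^2$ contributes its mean $2\chi$. These terms add up to $Q[2\chi\lambda^Lhh']$, whose symbol is within $O(g/N)$ of the stated one. The terms with $|E|=1$ are discarded, and those with $E=\emptyset$ give the mean.

The $L^p$ bound follows from Lemmas 4 and 9. The cubic sum is at most a constant times the tame polynomial $\Gamma(F)/L$. Its $L^4$ norm is $O(L^{-1}N(g/N)^{3/2})=O(\delta)$. ∎

Flips change the slice, so we need families of correctors. A family $(F_\rho)_{\rho\in[0,1]}$ is *smooth* if the coefficients of $a$ and the functions $(1+|k|)^4r_k$ are bounded in $C^3([0,1])$. It defines a function $\mathbf F(\eta)=F_{|\eta|/N}(\eta)$ on $\mathcal X$.

**Lemma 11 (Flips).** *For a smooth family, $|\nabla_x\mathbf F|\lesssim1$ and $\|\nabla_x\mathbf F\|_{L^p(\nu_K)}\lesssim N^{-1/2}$. Let $b$ be local and $j=s_0b$. Then, on $\mathcal X_K$ and up to a negligible function,*
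$$\sum_x\tau_xb\,(e^{\nabla_x\mathbf F}-1)=N\,\mathbb E_\rho[j\,\partial_0F]+O(1)+Q\big[\tilde j\,\partial_\rho\hat F+2\tilde j'\hat F+\tilde b\hat F^2\big],$$
*where $O(1)$ is a constant.*

*Proof.* Let $F'$ be obtained by differentiating the coefficients of $F$ in $\rho$. It is a corrector with symbol $\partial_\rho\hat F$.

At fixed $\eta$, the derivative of $F_\rho(\eta)$ in $\rho$ is $F'-\sum_y\partial_yF$. Since $\sum_y\partial_y$ commutes with $\mathcal S$, this equals $F^{(1)}+\beta_1\sum_y\omega_y$, with $F^{(1)}$ a corrector and $\beta_1=O(1)$. In the same way the second derivative is $F^{(2)}+\beta_2\sum_y\omega_y-N\beta_1$, and the third is $O(N)$. Taylor's formula gives
$$\nabla_x\mathbf F=s_x\Big(\partial_xF+\frac{F^{(1)}}N\Big)+\frac{\beta_1}{2N}+\frac1N\Big(\partial_xF^{(1)}+\frac{F^{(2)}}{2N}+O(1/N)\Big).\tag{10}$$
A tame $f$ satisfies $|\partial_xf|_1\lesssim1$ and $|\partial_xf|_2\lesssim N^{-1/2}$. This proves the first two claims.

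*First order.* The last bracket in (10) is bounded, and is $O(N^{-1/2})$ in $L^4$. Also $N^{-1}\Sigma(j-\tilde j)\,F^{(1)}$ is small by (4). On the slice, $\Sigma\partial_0F+F^{(1)}=F'$. So, up to a small function and a bounded constant,
$$\sum_x\tau_xb\,\nabla_x\mathbf F=\tilde jF'+\Sigma\big((j-\tilde j)\,\partial_0F\big).$$
The last product is a sum of terms $j(A_0)F(A\cup0)\,\omega_{A_0}\omega_A$ with $A_0\ne\emptyset$. We sort them into four classes.

* If $A\cap A_0\ne\emptyset$, then $A\cup0$ is crowded. After applying $\Sigma$, these terms have $\ell^1$ norm $O(g)$. They give the constant $N\mathbb E_\rho[j\partial_0F]$. By translation invariance, their other coefficients have $\ell^2$ norm $O(g/\sqrt N)$.
* The disjoint terms coming from $F_3$ have $\ell^2$ norm $O(|F_3|_2)=O(\delta)$, by (9).
* The disjoint terms coming from $F_2$ with $|A_0|\ge2$ are supported on crowded sets. They are tame, by (9).
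* The remaining terms equal $Q[2h_k\sum_yj(\{y\})\cos(2\pi k\cdot y/L)]$, up to the translates of a local function of size $O(g/N)$. This symbol is $2\tilde j'\hat F_k+O(g/N)$.

*Higher orders.* The sum of all terms of order at least two is bounded in absolute value by a multiple of the tame polynomial $\Sigma(\partial_0F)^2+(F^{(1)})^2/N+1$. So it suffices to identify it up to $O(\delta)$ in $L^4$.

The terms of order at least three are $O(N^{-1/2})$ in $L^4$. In the quadratic term, Lemma 9 and (10) let us replace $\nabla_x\mathbf F$ by $s_x\sum_v\check h(x-v)\omega_v$, at a cost $O(\delta)$. The monomials anchored at a site coming from $b$ then contribute $O(N^{-1/2})$, by (9). What remains is a bounded constant plus $Q[\tilde bh^2]$. ∎

### 4.3 Integration by parts and conjugation

**Lemma 12 (Integration by parts).** *Let $\mu,\mu'$ be tilted by correctors $\Phi,\Phi'$, and let $a$ be local.*

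1. *If $f$ is negligible, then $\mu(f^2)\lesssim1$, $|\mu(fv^2)|\lesssim\|v\|_\mu^2$ and $|\mu(fv)|\lesssim\delta\|v\|_\mu$.*
2. *$|\mathrm{Cov}_{\mu'}(\Sigma a,v)|\lesssim\sqrt g\,\|v\|_\mu$.*
3. *Put $q_k=\hat\Phi_k/\kappa$, $S_k=\chi/(1-\chi q_k)$ for $k\ne0$, and $S_0=0$. Then*
$$\mu(\Sigma a)=N\tilde a+\frac1\kappa\mathbb E_\rho[\Phi\,\Sigma a]+\frac{\tilde a''}2\sum_k(S_k-\chi-\chi^2q_k)+o(1).$$

*Proof.* For a polynomial $f$, let $\varphi=(1-\mathcal S)^{-1}f$ and
$$\Theta=\varphi+\frac{L^2}2\sum_e\nabla_e\varphi\,(e^{\nabla_e\Phi'/\kappa}-1).$$
Since $\mathcal S$ is symmetric under $\nu_K$,
$$\mu'(fv)=\mu'(\Theta v)+\frac{L^2}2\sum_e\mu'\big(e^{\nabla_e\Phi'/\kappa}\,\nabla_e\varphi\,\nabla_ev\big).\tag{11}$$
The last term is $O(\|\Gamma(\varphi)\|_{L^2(\nu_K)}^{1/2}\|v\|_\mu)$.

*Part 1.* The first two bounds follow from Lemmas 4 and 6. The third is clear for small $f$. Let $f$ be tame and supported on crowded sets, and take $\mu'=\mu$. By (8) and Lemma 4, $\varphi^2$ and $\Gamma(\varphi)$ are $O(g/N)$ in every $L^p$. Hence $|\Theta|\lesssim|\varphi|+(\Gamma(\varphi)\Gamma(\Phi))^{1/2}$ is $O(g/\sqrt N)$ in $L^4$, and (11) applies.

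*Part 2.* Take $f=\Sigma a^\circ$, so that $\varphi$ is a corrector. By Lemma 10, up to a small function,
$$\Theta=\kappa^{-1}\mathbb E_\rho\Gamma(\varphi,\Phi')+Q\big[\hat\varphi\,(1+2\chi\lambda\hat\Phi'/\kappa)\big].\tag{12}$$
So $\Theta$ is a constant plus a function bounded in $L^4$. Apply (11) to $v-\mu'(v)$.

*Part 3.* Take $\mu'=\mu$ and $v=1$, so that $\mu(f)=\mu(\Theta)$. For any corrector $\varphi$, formula (12) holds, and Parseval's identity gives $\mathbb E_\rho[\varphi\Phi]=\frac12\chi^2\sum_k\hat\varphi_k\hat\Phi_k+o(1)$.

First let $\varphi=Q[\mathbf 1_{\{k,-k\}}]$ for a fixed $k\ne0$. By Lemma 10, the identity $\mu(f)=\mu(\Theta)$ becomes $\mu(\varphi)=\chi^2q_k+\chi q_k\mu(\varphi)+o(1)$. Thus $\mu(\varphi)=S_k-\chi+o(1)$. Truncating in $\ell^2$ and using Lemma 4, we get
$$\mu(Q[h])=\frac12\sum_kh_k(S_k-\chi)+o(1)\qquad\text{whenever }|h_k|\lesssim(1+|k|)^{-2}.$$

Now let $f=\Sigma a^\circ$. Then $\mathbb E_\rho\Gamma(\varphi,\Phi)=\mathbb E_\rho[\Phi\Sigma a]-\mathbb E_\rho[\varphi\Phi]$. Frequency $k$ contributes
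$$\frac{\tilde a''}{2}\cdot\frac{(1+2\chi\lambda_kq_k)(S_k-\chi)-\chi^2q_k}{1+2\lambda_k}=\frac{\tilde a''}2\,(S_k-\chi-\chi^2q_k)$$
to $\mu(\Theta)-\kappa^{-1}\mathbb E_\rho[\Phi\Sigma a]$. ∎

**Proposition 13 (Conjugation).** *Let $b=b_\rho$ be local, and let $F=(1-\mathcal S)^{-1}\Sigma(b-c)^\circ+Q[r]$ be a smooth family. Put $q=\hat F/\kappa$ and $j=s_0b$. Let $b^1$ be local, with $|b^1-b|_1\le\delta/\sqrt N$. Then, on $\mathcal X_K$ and up to a negligible function,*
$$\kappa\,e^{-\mathbf F/\kappa}\mathcal Se^{\mathbf F/\kappa}+\sum_x\big(\tau_xb^1\,e^{\nabla_x\mathbf F/\kappa}-\tau_xc\big)=N\,\mathbb E_\rho[b^1-c]+\mathsf e+Q[\mathsf r],$$
*where*
$$\mathsf r=\tilde j\,\partial_\rho q-2\kappa\lambda q(1-\chi q)+(\tilde b''-\tilde c'')+2\tilde j'q+\tilde bq^2 .$$
*The polynomial $Q[\mathsf r]$ is tame, and $\mathsf e=O(g)$ is a constant. For $\rho$ in a fixed compact subset of $(0,1)$,*
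$$\mathsf e=\kappa^{-1}\mathcal C_L(b^*-c,\,b-c)+O(1),\qquad b^*(\eta)=\Big(\frac\rho{1-\rho}\Big)^{s_0}b(\eta^0).\tag{13}$$

*Proof.* The first term equals $\mathcal SF+\kappa^{-1}\Gamma(F)+O(L^2\sum_e|\nabla_eF|^3)$. On the slice, $\Sigma(b^1-c)=N\mathbb E_\rho[b^1-c]+\Sigma(b-c)^\circ$ up to a small function. Apply Lemma 10, and apply Lemma 11 to $F/\kappa$. By linearity, replacing $b^1$ by $b$ in Lemma 11 changes only the error terms. This gives the formula, with $|\mathsf r_k|\lesssim(1+|k|)^{-2}$ and
$$\kappa\,\mathsf e=\mathbb E_\rho\Gamma(F)+N\mathbb E_\rho[j\partial_0F]+O(\kappa).$$
By Lemma 10, $\mathbb E_\rho\Gamma(F)=\mathbb E_\rho[F\,\Sigma(b-c)]+O(1)$. The change of variables $\eta\mapsto\eta^0$ gives $N\mathbb E_\rho[j\partial_0F]=\mathbb E_\rho[F\,\Sigma(b^*-b)]$. The part $Q[r]$ of $F$ contributes $O(1)$, because $|\check r|\lesssim1/N$. This proves (13). ∎

## 5. The approximate invariant measure

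### 5.1 Construction

**Lemma 14 (Riccati equation).** *For $k\ne0$, equation (2) has a unique $C^1$ solution with $|q_k|\le1$. It satisfies $\|\kappa q_k-\tilde U''/(2\lambda_k)\|_{C^3}\lesssim|k|^{-4}$.*

*Proof.* Put $\Omega=\kappa\lambda_k$. The flow $\dot\rho_t=R(\rho_t)$ preserves $[0,1]$, and its first four derivatives in the initial point are $O(e^{Ct})$. Hence $Th(\rho)=\int_0^\infty e^{-2\Omega t}h(\rho_t)\,dt$ has norm $O(1/\Omega)$ on $C^4$. Equation (2) is equivalent to
$$q=T\big[\tilde U''+2\tilde Y'q+(B+D+2\Omega\chi)q^2\big].$$
This map is a contraction of a ball of radius $O(1/\Omega)$ in $C^4$. On $\{|q|\le1\}$ its Lipschitz constant for the supremum norm is at most $\frac12+O(1/\Omega)$, which gives uniqueness. Finally, (2) shows that $2\Omega q-\tilde U''=O(1/\Omega)$ in $C^3$. ∎

Let $G=(1-\mathcal S)^{-1}\Sigma U^\circ+Q[r]$, where $r_0=0$ and the other $r_k$ are chosen so that $\hat G_k=\kappa q_k$. By Lemma 14 this is a smooth family. Define the probability measure
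$$\hat\pi(\eta)=a_{|\eta|}\,e^{\mathbf G(\eta)/\kappa}.$$
Write $m_K=\hat\pi(\mathcal X_K)$ and $\hat\pi_K=\hat\pi(\cdot\mid\mathcal X_K)$. The constants $a_K$ are determined by requiring zero flux between slices:
$$\mathsf c_K:=m_K\,\hat\pi_K(\Sigma c^+)=m_{K+1}\,\hat\pi_{K+1}(\Sigma c^-).\tag{14}$$
Define $\varepsilon_K$ by $a_{K+1}/a_K=z(K/N)\,e^{-\varepsilon_K}$, with $\varepsilon_N=\varepsilon_{N-1}$. Let $W^\dagger=(\hat\pi\mathcal L)/\hat\pi$.

**Proposition 15 (Approximate invariance).**

1. *$|\varepsilon_K|\lesssim g/N$ and $|\varepsilon_{K+1}-\varepsilon_K|\lesssim1/N$.*
2. *$W^\dagger$ is negligible on every slice.*
3. *Formula (3) holds with $m_K$ in place of $\pi(\mathcal X_K)$.*

*Proof. Part 1.* Let $K\le2N/3$ and $b=(1-\eta_0)c(\eta^0)$. By (14),
$$\frac{a_K}{a_{K+1}}=\frac{\hat\pi_K\big(\sum_x\tau_xb\;e^{\nabla_x\mathbf G/\kappa}\big)}{\hat\pi_K(\Sigma c^+)} .$$
Expand with Lemmas 11 and 12. The leading terms $N\tilde b$ and $NB$ are of order $N$, and their ratio is $1/z$. The next terms are $N$ times smooth linear combinations of boundedly many coefficients $G_\rho(A)$. By Lemma 9, they and their derivatives in $\rho$ are $O(g)$. The remainders are $O(1)$. This gives both bounds. For $K\ge N/3$, exchange the roles of particles and holes.

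*Part 2.* Apply Proposition 13 with $b=c^\dagger$. Here $b^1$ is obtained from $c^\dagger$ by replacing $z$ with $a_{K+1}/a_K$ when $\eta_0=0$, and with $a_K/a_{K-1}$ when $\eta_0=1$. We have $\tilde j=R$ and $\tilde b=B+D$, so $\mathsf r_k=0$ for $k\ne0$ by (2). Thus $W^\dagger$ is a constant plus a negligible function.

By (14), $\hat\pi_K(W^\dagger)=0$. Lemma 12 then shows that the constant is $O(\delta)$, which proves part 2. For later use we record the resulting identity, valid on compact subsets of $(0,1)$:
$$N\varepsilon_K(D-B)+\kappa^{-1}\mathcal C_L\big((c^\dagger)^*-c,\;c^\dagger-c\big)=O(1).\tag{15}$$

*Part 3.* For local $a$ we have $\mathbb E_\rho[G\,\Sigma a]=\mathcal C_L(a,U)+\frac12\chi^2\tilde a''\sum_kr_k+o(1)$. Insert this into Lemma 12(3) with $a=c^\pm$. By (14), Lemma 22 and $g^2=o(N)$, uniformly on $I$,
$$\log\frac{m_{K+1}}{m_K}=\log\frac{B(\rho)}{D(\rho+1/N)}+\frac{gE_1(\rho)+E_0(\rho)}N+o(1/N).$$
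The first term is $-V'(\rho+\frac1{2N})-\frac1{2N}(\log BD)'(\rho)+O(N^{-2})$. Summing over $K$ gives the claim. ∎

### 5.2 The weight

The slices near $\rho_0$ have exponentially small mass, so an estimate in $L^2(\hat\pi)$ says little about them. We compensate with a weight $\Psi$.

Fix a smooth function $\vartheta$ on $[0,1]$ that equals $V'$ on $I$. Outside $I$, we require that it is bounded away from zero, has the sign of $V'$, and satisfies $|\vartheta|\le|V'|$. Fix a compact interval $J$, with $I\subset J\subset(0,1)$, outside which $|V'|\ge2|\vartheta|$. Let $b_\theta=c\,e^{\theta s_0}$ and $F_\rho=(1-\mathcal S)^{-1}\Sigma(b_{\vartheta(\rho)}-c)^\circ$. For a constant $M\ge1$ to be chosen, define
$$\Psi=\psi_{|\eta|}\,e^{\mathbf F/\kappa},\qquad\frac{\psi_{K+1}}{\psi_K}=\exp\big((1-M/N)\,\vartheta(K/N)+\varepsilon_K\big),\qquad W=\frac{\mathcal L\Psi}\Psi .$$

**Proposition 16 (The weight is almost superharmonic).** *On $\mathcal X_K$, the function $W$ is the sum of a constant $\overline W_K$, a tame polynomial and a negligible function. With constants independent of $M$,*
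$$\overline W_K\le C-C^{-1}\big(M\,\mathbf 1_{\rho\notin I}+N\,\mathbf 1_{\rho\notin J}\big).$$

*Proof.* Let $\mathcal H(\theta)=B(e^\theta-1)+D(e^{-\theta}-1)$. This function is strictly convex and vanishes at $0$ and $V'$. Put $\theta=(1-M/N)\vartheta$. Propositions 13 and 15 give the decomposition, with
$$\overline W_K=N\mathcal H(\theta+\varepsilon_K)+\mathsf e+O(1).$$
Outside $J$ we have $\mathcal H(\theta)\le-C^{-1}$ and $\mathsf e=O(g)$, which suffices.

On $J$ we use (13). The identities $b_{V'}^*=c^\dagger$ and $(c^\dagger)^*=b_{V'}$, the symmetry of $\mathcal C_L$, and (15) give
$$N\mathcal H(V'+\varepsilon_K)+\kappa^{-1}\mathcal C_L(b_{V'}^*-c,\,b_{V'}-c)=O(1).$$
The functions $t\mapsto N(\mathcal H(t+\varepsilon_K)-\mathcal H(t))$ and $t\mapsto\mathcal C_L(b_t^*-c,b_t-c)$ are $O(g)$-Lipschitz on bounded sets. Therefore
$$\overline W_K=N\mathcal H(\theta)+O(1+g|V'-\theta|).$$
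On $I$, we have $\mathcal H(\theta)\le0$ and $g|V'-\theta|=o(1)$. On $J\setminus I$, we have $\mathcal H(\theta)\le-C^{-1}|V'-\theta|$ and $|V'-\theta|\gtrsim M/N$. ∎

### 5.3 Energy inequalities

In this subsection $\mu$ is either $\hat\pi$ or $\Psi\hat\pi$. Write $w_K=\mu(\mathcal X_K)$. The conditional measure $\mu_K$ is tilted by $\Phi=G$ or $\Phi=G+F$, and $w_K(N-K)\asymp w_{K+1}(K+1)$. For a function $u$ on $\mathcal X$, put
$$p_K=\mu_K(u),\qquad v=u-p_{|\eta|},\qquad\|v\|_K=\|v\|_{\mu_K},$$
$$\mathcal D_\mu(u)=\sum_Kw_K\Big(\|v\|_K^2+(N-K)(p_{K+1}-p_K)^2\Big).$$

**Lemma 17 (Neighboring slices).** *We have $\nu_{K+1}(e^{\mathbf\Phi/\kappa})/\nu_K(e^{\mathbf\Phi/\kappa})=1+O(N^{-1/2})$, and*
$$\mathcal D_\mu(u)\lesssim\mu\Big(\Gamma(u)+\sum_x(\nabla_xu)^2\Big).$$

*Proof.* Let $K<N/2$. Sample $\eta$ from $\mu_K$ and fill a uniformly chosen empty site. The law of the result has density
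$$\frac{\nu_{K+1}(e^{\mathbf\Phi/\kappa})}{\nu_K(e^{\mathbf\Phi/\kappa})}\cdot\frac1{K+1}\sum_x\eta_x\,e^{\nabla_x\mathbf\Phi/\kappa}$$
with respect to $\mu_{K+1}$. The second factor is $1+O(N^{-1/2})$ in $L^4(\nu_{K+1})$. This follows from Jensen's inequality and Lemma 11, because
$$\nu_{K+1}\big(|\nabla_0\mathbf\Phi|^4\,\big|\,\eta_0=1\big)=\nu_K\big(|\nabla_0\mathbf\Phi|^4\,\big|\,\eta_0=0\big)\lesssim N^{-2}.$$
The density integrates to one, so the first claim follows. We also obtain
$$N(p_{K+1}-p_K)^2\lesssim\mu_K\Big(\sum_x(\nabla_xu)^2\Big)+\mu_{K+1}(v^2).$$
Multiply by $w_K\lesssim w_{K+1}$. The case $K\ge N/2$ is symmetric. Sum over $K$ and use the Poincaré inequality of Lemma 6. ∎

Let $\mathcal T$ be the adjoint of $\mathcal L$ in $L^2(\hat\pi)$. Then $\mathcal T=\mathcal L^\dagger+W^\dagger$, where $\mathcal L^\dagger$ is the Markov generator with rates $\mathcal L^\dagger(\eta,\eta')=\mathcal L(\eta',\eta)\hat\pi(\eta')/\hat\pi(\eta)$.

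**Proposition 18 (Energy inequalities).** *For $\mu=\hat\pi$,*
$$C^{-1}\mathcal D_{\hat\pi}(u)\le-\hat\pi(u\mathcal Tu)+C\delta^2\hat\pi(u^2).\tag{16}$$
*For $\mu=\Psi\hat\pi$ and a suitable $M$,*
$$C^{-1}\Big(\mathcal D_\mu(u)+\mu(u^2)+N\mu(u^2\mathbf 1_{\rho\notin J})\Big)\le-\mu(u\mathcal Tu)+C\sum_{K\in NI}w_Kp_K^2.\tag{17}$$

*Proof.* We have $\mu(\mathcal T(u^2))=\mu(Wu^2)$, where $W$ is replaced by $0$ when $\mu=\hat\pi$. Hence
$$-2\mu(u\mathcal Tu)=\mu\Big(\sum_{\eta'}\mathcal L^\dagger(\eta,\eta')\,(u(\eta')-u(\eta))^2\Big)-\mu\big((W+W^\dagger)u^2\big).$$
The rates of $\mathcal L^\dagger$ are comparable to those of $\mathcal L$. By Lemmas 6 and 17, the first term is at least $C^{-1}(\mathcal D_\mu(u)+\kappa\sum_Kw_K\|v\|_K^2)$.

For $\mu=\hat\pi$, Lemma 12 and $\hat\pi_K(W^\dagger)=0$ give $|\hat\pi_K(W^\dagger u^2)|\lesssim\delta^2p_K^2+\|v\|_K^2$.

For $\mu=\Psi\hat\pi$, Lemmas 6 and 12 give
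$$\mu_K\big((W+W^\dagger)u^2\big)\le(\overline W_K+C)\,\mu_K(u^2)+C\|v\|_K^2 .$$
Choose $M$ so that $\overline W_K+C\le-1$ outside $I$. In both cases the terms $\|v\|_K^2$ are absorbed when $\kappa$ is large. ∎

## 6. Reduction to a birth-and-death chain

From now on $\kappa$ and $M$ are fixed, and constants may depend on them. Let $K_\pm=\lfloor N\rho_\pm\rfloor$ and $K_0=\lfloor N\rho_0\rfloor$. The two *basins* are $\{K\le K_0\}$ and $\{K>K_0\}$.

By Proposition 15 and Lemma 17, for all $K$,
$$\frac{m_{K+1}}{m_K}=z(\rho)\,\frac{N-K}{K+1}\,\big(1+O(N^{-1/2})\big).$$
The zeros of $V'$ are simple. So if $j$ is in the basin of $K_\pm$ and $i$ lies between $K_\pm$ and $j$, then
$$m_j\lesssim m_i\,e^{-(j-i)^2/(CN)}.\tag{18}$$

We need the following two results.

**Proposition 19 (One slow mode).** *The number $\mathtt{gap}$ is a simple eigenvalue of $-\mathcal L$, and $\mathtt{gap}\le e^{-N/C}$. For a suitable real right eigenfunction $f$ and real left eigenmeasure $\sigma$, uniformly in $\eta$ and $t\ge N^2$,*
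$$\|P_t(\eta,\cdot)-\pi-e^{-\mathtt{gap}\,t}f(\eta)\,\sigma\|_{TV}=o(1).\tag{19}$$

**Proposition 20 (Reduction).** *Let $\sigma$ be a real signed measure with $\sigma\mathcal L=-\lambda\sigma$ and $0\le\lambda\le e^{-N/C}$. Put $\bar p_K=\sigma(\mathcal X_K)/m_K$ and $\mathsf P=\max_\pm|\bar p_{K_\pm}|$. Uniformly in $K\in NI$,*
$$\bar p_K=\bar p_{K_-}+\lambda\,\sigma(\mathcal X^+)\sum_{K_-\le j<K\wedge K_+}\frac1{\mathsf c_j}+o(\mathsf P).\tag{20}$$
*Moreover,*
$$\sigma(\mathcal X^\pm)=\hat\pi(\mathcal X^\pm)\big(\bar p_{K_\pm}+o(\mathsf P)\big).\tag{21}$$

### 6.1 Proof of the theorems

*Proof of Theorem 1.* Apply Proposition 20 with $\lambda=\mathtt{gap}$. Since $\sigma(\mathcal X)=0$, equation (21) gives $\bar p_{K_\pm}=\pm\sigma(\mathcal X^+)/\hat\pi(\mathcal X^\pm)+o(\mathsf P)$. The proof of Proposition 20 shows that $\mathsf P>0$ when $\sigma\neq0$. Hence $\sigma(\mathcal X^+)\ne0$, and (20) with $K=K_+$ yields
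$$\mathtt{gap}\sum_{K_-\le j<K_+}\frac1{\mathsf c_j}\;\sim\;\frac1{\hat\pi(\mathcal X^-)}+\frac1{\hat\pi(\mathcal X^+)} .$$

We evaluate both sides by Laplace's method, using Proposition 15(3), (18) and $\mathsf c_j\sim NB(j/N)m_j$. Since $g=o(\sqrt N)$, the term $gE_1$ does not affect the Gaussian sums. We get
$$\hat\pi(\mathcal X^\pm)\sim m_{K_\pm}\sqrt{\frac{2\pi N}{V''(\rho_\pm)}},\qquad\sum_j\frac1{\mathsf c_j}\sim\frac1{NB(\rho_0)\,m_{K_0}}\sqrt{\frac{2\pi N}{|V''(\rho_0)|}} .$$
At the roots, $B=D$ and $V''=-R'/B$. With (3) for the ratios $m_{K_0}/m_{K_\pm}$, this gives
$$\Big(\hat\pi(\mathcal X^\pm)\sum_j\mathsf c_j^{-1}\Big)^{-1}\sim\mathsf k_\pm.\tag{22}$$
The theorem follows. ∎

*Proof of Theorem 3.* Apply Proposition 20 with $\sigma=\pi$ and $\lambda=0$. Then $\bar p_K$ is asymptotically constant on $NI$. By (21) the constant is $1$, and $\pi(\mathcal X^\pm)\sim\hat\pi(\mathcal X^\pm)$. Conclude by Proposition 15(3) and (22). ∎

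*Proof of Theorem 2.* Normalize $\|\sigma\|_{TV}=1$ in (19), and let $\pi^\pm=\pi(\cdot\mid\mathcal X^\pm)$. By stationarity and Theorem 3,
$$\|\pi^\pm\mathcal L\|_{TV}\lesssim N\,\pi(\mathcal X_{K_0}\cup\mathcal X_{K_0+1})/\pi(\mathcal X^\pm)\le e^{-N/C}.$$
Thus (19) at time $N^2$ gives $\pi^\pm=\pi+\pi^\pm(f)\sigma+o(1)$. After a change of sign, it follows that $\sigma=\pi^+-\pi^-+o(1)$ and $\pi^\pm(f)=\pm\pi(\mathcal X^\mp)+o(1)$.

Evaluating (19) on $\mathcal X^\pm$ and using positivity, we also get
$$-\pi(\mathcal X^+)-o(1)\le f\le\pi(\mathcal X^-)+o(1).$$
Hence $\max|f|=\max_\pm\pi(\mathcal X^\pm)+o(1)=p_*+o(1)$. Now use (19) and Theorem 1. ∎

### 6.2 Proof of Proposition 19

We use the discrete Hardy inequality [24]: for positive weights $m_j,n_j$,
$$\sum_{j\ge0}m_j(p_j-p_0)^2\le4\sup_i\Big(\sum_{j>i}m_j\sum_{j\le i}\frac1{n_j}\Big)\sum_{j\ge0}n_j(p_{j+1}-p_j)^2 .$$
Apply it on each side of $K_\pm$, within the corresponding basin, with $n_j=m_j(N-j)\gtrsim N\min(m_j,m_{j+1})$. By (18) the supremum is bounded.

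Let $\Pi$ be the orthogonal projection of $L^2(\hat\pi)$ on the span of $\mathbf 1_{\mathcal X^\pm}$. We have just shown that $\hat\pi(u^2)\lesssim\mathcal D_{\hat\pi}(u)$ when $\Pi u=0$. By (16), there is a constant $\beta>0$ such that
$$-\hat\pi(u\mathcal Lu)\ge2\beta\,\hat\pi(u^2)\qquad\text{whenever }\Pi u=0.$$
In operator norm, $\|\mathcal L\|\le N^C$. Also $\|\mathcal L\Pi\|\le e^{-N/C}$ by (18), because $\mathcal L\mathbf 1_{\mathcal X^\pm}$ is $O(N)$ and is supported on $\mathcal X_{K_0}\cup\mathcal X_{K_0+1}$.

The operator $\mathcal L(1-\Pi)$ is block triangular. In the half-plane $\mathrm{Re}\,\xi\ge-\beta$ its only eigenvalue is $0$, with multiplicity two, and its resolvent has norm at most $N^C(1+|\xi|^{-1})$. By a Neumann series, $\mathcal L$ also has exactly two eigenvalues in this half-plane, and both are exponentially small. One is the simple eigenvalue $0$. The other is therefore real and simple, and equals $-\mathtt{gap}$.

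The rest of the semigroup is a contour integral over the boundary of $\{\mathrm{Re}\,\xi\le-\beta,\ |\xi|\le2\|\mathcal L\|\}$. Its norm is at most $N^Ce^{-\beta t}$. Since $\min\hat\pi\ge e^{-CN}$, (19) follows. ∎

### 6.3 Proof of Proposition 20

Let $u=\sigma/\hat\pi$, so that $\mathcal Tu=-\lambda u$. We use the notation of Section 5.3 with $\mu=\Psi\hat\pi$. On $NI$, the consecutive ratios of $a_K\psi_K\binom NK$ are $1+O(1/N)$. By Lemmas 6 and 17, we can normalize $\Psi$ so that
$$w_K\asymp1,\qquad w_{K+1}/w_K=1+O(N^{-1/2})\qquad(K\in NI).\tag{23}$$
Put $\mathsf M^2=\mu(u^2)/N$. We first prove the statements with $o(\mathsf M)$ in place of $o(\mathsf P)$. By (17),
$$\mathcal D_\mu(u)\lesssim N\mathsf M^2\lesssim\sum_{K\in NI}p_K^2.\tag{24}$$
Note also that $|\bar p_K-p_K|=|\hat\pi_K(v)|\lesssim\|v\|_K$.

**Step 1: $u$ is almost constant on most slices.** Let $\beta^\pm$ be the total birth and death rates of $\mathcal L^\dagger$, so that
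$$\mathcal L^\dagger p=\beta^+(p_{K+1}-p_K)+\beta^-(p_{K-1}-p_K).$$
By Lemmas 11 and 12,
$$\mu_K(\beta^+)=NB+O(g),\qquad\mu_K(\beta^-)=ND+O(g),\qquad|\mu_K(\beta^\pm v)|\lesssim\sqrt g\,\|v\|_K.\tag{25}$$
If $K\ge\delta^2N$, then $\sqrt g\le\delta\sqrt K$. If $K<\delta^2N$, then $\rho\notin J$ and $\beta^-\lesssim K\le\delta\sqrt{KN}$. In both cases,
$$|\mu_K(\beta^-v)|\lesssim\delta\sqrt K\,\big(\|v\|_K^2+N\mathbf 1_{\rho\notin J}\,\mu_K(v^2)\big)^{1/2}.$$
The same bound holds for $\beta^+$, with $N-K$ in place of $K$. Also $|\mu_K(W^\dagger v)|\lesssim\delta\|v\|_K$.

Apply (17) to $v$, whose slice means vanish, and use
$$-\mu(v\mathcal Tv)=\lambda\mu(v^2)+\mu\big(v\,(\mathcal L^\dagger p+W^\dagger p)\big).$$
By Cauchy–Schwarz and (24), we obtain
$$\sum_Kw_K\|v\|_K^2\lesssim\delta^2N\mathsf M^2.\tag{26}$$

**Step 2: short intervals.** Test $\sigma\mathcal L=-\lambda\sigma$ against the indicator of $\{|\eta|>K\}$. By (14) and Lemma 12(2), for $K\in NI$,
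$$\bar p_{K+1}-\bar p_K=\frac{\lambda\,\sigma(|\eta|>K)}{\mathsf c_K}+O\Big(\frac{\sqrt g}N\big(\|v\|_K+\|v\|_{K+1}\big)\Big).\tag{27}$$

We need a crude bound on $\sigma$. Cauchy–Schwarz gives $|\sigma(\mathcal X_i)|\lesssim m_iw_i^{-1/2}\sqrt N\,\mathsf M$. The factor $m_iw_i^{-1/2}$ is comparable to $(m_i/\psi_i)^{1/2}$, which decreases as $i$ moves away from $NI$. If $i'$ is the integer of $NI$ closest to $i$, then
$$|\sigma(\mathcal X_i)|\lesssim\sqrt N\,\mathsf M\,m_{i'}.\tag{28}$$

Let $\mathsf s_K$ be the middle term on the right of (20). By (18), (28) and $\lambda\sigma(\mathcal X)=0$, the first term on the right of (27) equals $\mathsf s_{K+1}-\mathsf s_K+O(e^{-N/C}\mathsf M)$.

Put $\ell=N^{-1/6}$. By (26) and (27), on any interval of densities in $I$ of length $O(\ell)$, the oscillation of $\bar p-\mathsf s$ is
$$O(\sqrt{g\ell}\,\delta\,\mathsf M)=O(N^{-1/36}\mathsf M).\tag{29}$$
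Equations (27) and (28) also give $|\mathsf s_{K_0+1}-\mathsf s_{K_0}|\le N\mathsf M$. By (18), the total variation of $\mathsf s$ on $\{|K-K_0|\ge\ell N/2\}$ is therefore $o(\mathsf M)$.

**Step 3: long intervals.** In dimension three, summing (27) over all of $I$ loses too much. We use the weighted equation instead.

Take two disjoint windows of length $\ell$ inside one component of $\{\rho\in I:\mathrm{dist}(\rho,R^{-1}(0))\ge\ell\}$. Let $\xi$ be a smooth function that rises from $0$ to $1$ on the first window, returns to $0$ on the second, and is constant elsewhere. We require $|\xi'|\lesssim\ell^{-1}$ and $|\xi''|\lesssim\ell^{-2}$. Put $\phi=\xi/R$ and $\phi_K=\phi(K/N)$. Since the roots are simple,
$$\frac1N\sum_K\phi_K^2\lesssim\ell^{-1},\qquad|\phi'|\lesssim\ell^{-2},\qquad|\phi''|\lesssim\ell^{-3}.$$
Integrate $\mathcal Tu=-\lambda u$ against $(\phi/w)\mu$:
$$\sum_K\phi_K\,\mu_K(\mathcal L^\dagger p)=-\sum_K\phi_Kp_K\big(\lambda+\mu_K(W^\dagger)\big)-\mu\big(v\,\Psi^{-1}\mathcal L(\Psi\phi/w)\big).\tag{30}$$

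Consider the right side. We have $\mu_K(W^\dagger)=O(\delta)$. The function $\Psi^{-1}\mathcal L(\Psi\phi/w)$ is $W\phi/w$, plus the two increments of $\phi/w$ multiplied by the total birth and death rates of the $\Psi$-transform of $\mathcal L$. Under $\mu_K$, the variance of $W$ is $O(1)$. The variances of these rates are $O(N)$, by Lemma 11. By (23) and (26), the right side of (30) is
$$O\big(N\mathsf M\delta\,(\ell^{-1/2}+N^{-1/2}\ell^{-2})\big)=o(N\mathsf M).$$

On the left side insert (25). By (24), $\sum_{K\in NI}(p_{K+1}-p_K)^2\lesssim\mathsf M^2$. So the $O(g)$ terms contribute $O(g\sqrt{N/\ell}\,\mathsf M)=o(N\mathsf M)$. Summation by parts turns the main terms into
$$-\sum_Kp_K\big(\xi'(K/N)+O(\ell^{-3}/N)\big).$$
We conclude that $N^{-1}\sum_Kp_K\,\xi'(K/N)=o(\mathsf M)$. By (26), replacing $p$ by $\bar p$ costs $O(\delta\ell^{-1/2}\mathsf M)=o(\mathsf M)$. Thus the averages of $\bar p$ over the two windows, weighted by $|\xi'|$, differ by $o(\mathsf M)$.

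**Step 4: conclusion.** By Steps 2 and 3, $\bar p-\mathsf s$ is constant up to $o(\mathsf M)$ on each of the four components. Estimate (29) carries this across the roots. This proves (20) with error $o(\mathsf M)$.

Since $\mathsf s$ is monotone, $|\bar p_K|\le\mathsf P+o(\mathsf M)$ on $NI$. Then (24) and (26) give $\mathsf M\lesssim\mathsf P$, which proves (20). To obtain (21), multiply (20) by $m_K$ and sum over a basin. By (18) and (28), the slices within $\ell N$ of $K_0$ and those outside $NI$ contribute $o(\mathsf M\,\hat\pi(\mathcal X^\pm))$. ∎

## Appendix A. The two-particle Green function

Let $\epsilon(p)=2\sum_i(1-\cos p_i)$, and let $\Delta$ be the lattice Laplacian. Let $\mathsf G_L$ be the kernel of $((2L^2)^{-1}-\Delta)^{-1}$ on $\Lambda$. The potential kernel of $\mathbb Z^d$ is
$$\mathsf a(x)=\int_{[-\pi,\pi]^d}\frac{1-\cos p\cdot x}{\epsilon(p)}\frac{dp}{(2\pi)^d},\qquad\Delta\mathsf a=\mathbf 1_{\{0\}}.$$
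For fixed $x$,
$$\mathsf G_L(0)-\mathsf G_L(x)=\mathsf a(x)+O(g/N),\qquad\frac N{2L^2}\mathsf G_L(0)=\sum_k\frac1{1+2\lambda_k^L}=C_1g+C_0+o(1),\tag{31}$$
with $C_1=1/(4\pi)$ if $d=2$.

Both statements follow by comparing Fourier sums with integrals. In the first, removing the mass and applying the midpoint rule each cost $O(N^{-1}(1+|k|)^{-2})$ at frequency $k$. In the second, the term $k\ne0$ differs from the integral of $1/(2L^2\epsilon(2\pi\,\cdot/L))$ over its unit cell by $O(|k|^{-4})$, and this difference converges for each $k$. The integral outside the central cell is evaluated using $1/\epsilon(p)=|p|^{-2}+O(1)$.

**Lemma 21 (Two particles).** *For local $a$, the part of degree two of $(1-\mathcal S)^{-1}\Sigma a$ is $Q[h]$, where*
$$h_k=\frac{\tilde a''}{1+2\lambda_k}+O(g/N),\qquad|h_k|\lesssim(1+|k|)^{-2}.$$
*For fixed $x$, we have $N\check h(x)=\tilde a''(C_1g+C_0)+L^{d-2}\mathsf b(x)+o(1)$, where $\mathsf b(x)$ is linear in $a$ and does not depend on $L$.*

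*Proof.* The part of degree two of $\Sigma a$ is $\frac12\sum_{x\ne y}\mathsf w(x-y)\omega_x\omega_y$. Here $\mathsf w$ is even and finitely supported, $\mathsf w(0)=0$, and $\sum\mathsf w=\tilde a''$. Away from the origin, the kernel $\check h$ solves $(1-2L^2\Delta')\check h=\mathsf w$, where $\Delta'$ is the Laplacian without the edges at $0$.

Define $\check h(0)$ by requiring $(1-2L^2\Delta)\check h(0)=0$. Then
$$(1-2L^2\Delta)\check h=\mathsf w+\mathsf w_L,\qquad\mathsf w_L(x)=2L^2\big(\check h(x)-\check h(0)\big)\mathbf 1_{|x|=1}.\tag{32}$$
So $2L^2\check h=\mathsf G_L*(\mathsf w+\mathsf w_L)$, and $\mathsf w_L$ solves a linear system of size $2d$. By (31), this system is within $O(g/N)$ of
$$\mathsf w_\infty(x)=\varphi(x)-\varphi(0)\quad(|x|=1),\qquad\varphi=-\mathsf a*(\mathsf w+\mathsf w_\infty).$$

Any solution of the limiting system satisfies $\sum\mathsf w_\infty=\Delta\varphi(0)=0$. If $\mathsf w=0$, then $\varphi$ tends to zero at infinity and $\Delta'\varphi=0$ on $\mathbb Z^d\setminus\{0\}$. The maximum principle then gives $\varphi=0$. So the limiting system is invertible, and $\mathsf w_L=\mathsf w_\infty+O(g/N)$.

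By evenness, the Fourier transform of $\mathsf w+\mathsf w_L$ is $\tilde a''+O(g/N+|k|^2/L^2)$. All the claims follow from (31) and (32), with $\mathsf b=\varphi/2$. ∎

**Lemma 22 (Expansion of $\mathcal C_L$).** *For local $a,b$, we have $\mathcal C_L(a,b)=g\,\mathcal C^{(1)}(a,b)+\mathcal C^{(0)}(a,b)+o(1)$ uniformly in $\rho$. The forms $\mathcal C^{(0)},\mathcal C^{(1)}$ depend polynomially on $\rho$, and $\mathcal C^{(1)}$ is given by (1).*

*Proof.* Different degrees are orthogonal. For two monomials $\omega_A,\omega_{A'}$ of degree $n$, the form equals
$$\chi^nL^{d-2}\int_0^\infty e^{-s/L^2}\,\mathsf p_L(s)\,ds,\qquad\mathsf p_L(s)=\sum_x\mathbb P(A_{s/L^2}=A'+x)\lesssim\zeta_{s/L^2}^{\,n-1}.$$
For $s\le L^{3/2}$, coupling with the process on $\mathbb Z^d$ gives $\mathsf p_L(s)=\mathsf p_\infty(s)+O(L^{-10})$. If $n\ge3$, the integral is therefore $\int_0^\infty\mathsf p_\infty+O(L^{-3/2})$. Such terms contribute only to $\mathcal C^{(0)}$ when $d=2$, and only to $\mathcal C^{(1)}$ when $d=3$.

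Degree two contributes $\chi^2\sum_{\{x,y\}}b(\{x,y\})\,N\check h(x-y)$, and $\sum_{\{x,y\}}b(\{x,y\})=\tilde b''/2$. Lemma 21 gives the expansion, and gives (1) for $d=2$. For $d=3$, the integral above converges to $\int_0^\infty\mathsf p_\infty$ for $n=2$ as well. This identifies the coefficient of $L$. ∎
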